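\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Int}{\operatorname{int}}

\title[Irreducible four-manifolds with negative $c_1^2$]{Irreducible Four-Manifolds with Finite Cyclic Fundamental Group and Negative $c_1^2$}
\author{Claude}
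\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
For every cyclic group of even order, we construct closed irreducible smooth four-manifolds with that fundamental group and arbitrarily negative $c_1^2=2e+3\sigma$. Thus the inequality $e\geq\frac32|\sigma|$, conjectured for simply connected irreducible four-manifolds, fails already for the group $\Z/2$. The construction joins blown-up Enriques surfaces along circles, so that Klein bottles in the summands combine into tori that meet the exceptional spheres. Knot surgery on these tori destroys the symmetry that a blowup imposes on the Real Seiberg--Witten degree. Each resulting homeomorphism type has infinitely many irreducible smooth structures. For every even order at least six, we also obtain irreducible examples with $b_2^+=1$ and $b_2^-=10$.
\end{abstract}
\maketitle

\section{Introduction}

We construct irreducible smooth four-manifolds with finite cyclic fundamental group and arbitrarily negative $c_1^2$. A closed four-manifold is \emph{irreducible} if, whenever it is written as a smooth connected sum of two manifolds, one of them is a homotopy sphere. The geography problem asks which Euler characteristics and signatures such manifolds can have. In the simply connected case, the $3/2$-conjecture predicts that
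\begin{equation}\label{eq:threehalves}
e\geq\tfrac32|\sigma|,
\end{equation}
or equivalently that $2e+3\sigma\geq0$ for both orientations; see \cite[Chapter~10]{GS} and \cite{St}. We show that \eqref{eq:threehalves} fails, by an arbitrarily large amount, for every cyclic fundamental group of even order.

\begin{theorem}\label{thm:main}
Let $m\geq1$ and $2\leq k\leq n$. There are infinitely many pairwise nondiffeomorphic closed oriented irreducible smooth four-manifolds $W$ such that
\[
\pi_1(W)\cong\Z/2m,\qquad
(e,\sigma,\chi_h,c_1^2)(W)=(12n+k,\,-8n-k,\,n,\,-k).
\]
All of them are homeomorphic to
\[
L_{2m}\#(2n-1)\CP\#(10n+k-1)\CPb.
\]
\end{theorem}

We use the usual abbreviations $\chi_h=(e+\sigma)/4$ and $c_1^2=2e+3\sigma$. The manifold $L_{2m}$ is a spun lens space, a smooth rational homology four-sphere with fundamental group $\Z/2m$. Thus the examples split completely in the topological category, and their irreducibility is a smooth phenomenon.

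The main source of irreducible four-manifolds with finite fundamental group is symplectic topology. A minimal symplectic manifold with such a group is irreducible \cite{HKo}, but it also satisfies $c_1^2\geq0$ \cite{T,Liu}. Recent examples with cyclic groups include those of Akhmedov, Park, Sakall\i\ and Yeung \cite{APSY} in signature one and of Baykur \cite{Bay} in signature zero. Arabadji and Morgan \cite{AM} fill almost all of the region \eqref{eq:threehalves} with irreducible manifolds whose group is $\Z/2$. Baykur, Stipsicz and Szab\'o \cite{BSS} obtain exotic structures on almost all smoothable manifolds with odd form and group $\Z/(4j+2)$, without requiring irreducibility. To our knowledge, no irreducible manifold with finite cyclic fundamental group was known outside the region \eqref{eq:threehalves}.

\begin{corollary}\label{cor:main}
For every $m\geq1$ and every integer $c\leq-2$, there are infinitely many closed irreducible smooth four-manifolds with fundamental group $\Z/2m$ and $c_1^2=c$. They admit no Einstein metric and no symplectic form inducing their orientation.
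\end{corollary}

In Theorem~\ref{thm:smaller} we reach $c_1^2=-1$ for every $m\geq3$. The smallest of these manifolds are homeomorphic to $L_{2m}\#\CP\#10\CPb$. With the opposite orientation they have $(e,\sigma)=(13,9)$. Our method needs a connected double cover. It does not settle the $3/2$-conjecture for simply connected manifolds, or its analogue for groups of odd order.

It is easy to lower $c_1^2$ by blowing up. The difficulty is to remove the exceptional spheres afterwards. A blowup makes the Seiberg--Witten invariant symmetric under a change of sign of the exceptional class. By the adjunction inequality, a square-zero torus in a manifold with $b_2^+>1$ and nonzero invariant has intersection number zero with that class, and the usual knot surgery \cite{FS2} preserves the symmetry. We use instead the degree of the Real monopole map. It survives a sum along circles, and such sums contain square-zero tori meeting two exceptional spheres once each. A knot surgery on one of these tori multiplies the degree by three or by one, according to the relative sign of the two exceptional classes.

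The degree is due to Miyazawa \cite{M}. It refines the theories of Tian--Wang \cite{TW} and Nakamura \cite{N1,N2} in the manner of Bauer--Furuta \cite{BF}. The factor three, and the choice of a knot with a lens space surgery, come from Miyazawa's exotic projective planes in $S^4$. The nonvanishing for the Enriques surface goes back to Nakamura \cite{N2}. Related gluing formulas appear in \cite{N2,M,MPT,Bar}; we prove the version needed here by adapting Bauer's permutation of necks \cite{Bau}. The new ingredients are the tori and the use of their two Real spin$^c$ structures to prove irreducibility.

Section~\ref{sec:pair} constructs the basic summand, and Section~\ref{sec:sum} describes the sums and surgeries and finds their fundamental groups. Section~\ref{sec:degree} defines the degree and proves the gluing formula, which is applied to the summands in Section~\ref{sec:summands}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:irreducible}. Section~\ref{sec:smaller} gives the construction with $c_1^2=-1$.

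A tubular neighborhood of a submanifold $F$ is denoted by $\nu F$. The exterior of a knot $J\subset S^3$ is $C_J$, with meridian $\mu$ and Seifert longitude $\lambda$. Throughout, $O$ is the unknot and $K$ is the pretzel knot $P(-2,3,7)$, which has determinant one.

\section{The Enriques pair}\label{sec:pair}

Put $Q_1=x_0^2+x_1^2+x_2^2$ and $Q_2=x_0^2+2x_1^2+3x_2^2$, and consider the quartics
\[
Q_1Q_2+x_3H=0
\]
in $\mathbb{CP}^3$, where $H$ is a cubic form. Such a quartic is smooth along the base locus $x_3=Q_1Q_2=0$ if $H$ is nonzero at the four points $x_3=Q_1=Q_2=0$. By Bertini's theorem, the general member is smooth. Choose a general real $H$ close to $x_3^3$. The resulting K3 surface $\widetilde\En$ has no real points. Its quotient by complex conjugation is a closed oriented manifold $\En$ with
\[
\pi_1(\En)=\Z/2,\qquad (e(\En),\sigma(\En))=(12,-8).
\]
This is a smooth model of the Enriques surface. Let $D=\En\#\CPb$.

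\begin{lemma}\label{lem:klein}
There is a Klein bottle $B\subset D$ with a tubular neighborhood
\begin{equation}\label{eq:nuB}
\nu B=\bigl([-1,1]\times S^1\times D^2\bigr)\big/\,(1,z,y)\sim(-1,\bar z,\bar y)
\end{equation}
whose intersection with the exceptional sphere is the disk $\{(1,1)\}\times D^2$. Inclusion induces an isomorphism $\pi_1(D\setminus\Int\nu B)\cong\pi_1(D)=\Z/2$, and the $z$-circle represents the generator.
\end{lemma}

\begin{proof}
The conic $x_3=Q_1=0$ is an invariant sphere of square $-2$ in $\widetilde\En$. Its quotient is a projective plane $P\subset\En$ with normal Euler number $-1$, whose one-sided curve generates $\pi_1(\En)$. Take the connected sum of $P$ with a standard projective plane of normal Euler number $+2$ in a small ball. This gives a Klein bottle with normal Euler number $+1$. Regard it as a circle bundle over a circle. Modulo two, its fiber is homologous to the sum of the one-sided curves in the two projective planes. Hence the fiber generates $\pi_1(\En)$.

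Blow up a point of this Klein bottle, and let $B$ be the proper transform. It has normal Euler number zero and meets the exceptional sphere once, transversely. Plane bundles over a closed surface are classified by $w_1$ and the twisted Euler number, which gives \eqref{eq:nuB}. The punctured exceptional sphere is a nullhomotopy of the meridian of $B$, so removing $B$ does not change the fundamental group.
\end{proof}

We write $(s,z,y)$ for the coordinates in \eqref{eq:nuB}, with $y=y_1+iy_2$. The equations $y=\pm\frac12$ define two disjoint parallel copies $B^\pm$ of $B$. Each meets the exceptional sphere once and has the nowhere zero normal field $\partial/\partial y_1$.

\section{The sums and their fundamental groups}\label{sec:sum}

A \emph{circle sum} of two oriented four-manifolds is formed by removing a neighborhood $S^1\times B^3$ of a framed loop from each, and gluing the boundaries by the product of the identity of $S^1$ with a reflection of $S^2$. Both $e$ and $\sigma$ are additive. The fundamental group is the free product of the two groups with the two loops identified.

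Let $X$ be a closed oriented four-manifold with $\pi_1(X)=\Z/2m$, and let $\widehat X$ be its connected $m$-fold cover, so that $\pi_1(\widehat X)=\Z/2$. We call a nonempty union $\TT\subset X$ of disjoint square-zero tori \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] Each torus has a pushoff whose fundamental group has image of order two both in $\pi_1(X\setminus\TT)$ and in $\pi_1(X)$.
\item[(A2)] The manifold $\widehat X$ is obtained from $S^1\times S^3$ by successive circle sums with copies of $\En$, along generators of the fundamental groups, followed by blowups with exceptional spheres $E_j$.
\item[(A3)] Each component of the inverse image of $\TT$ in $\widehat X$ has odd intersection number with exactly two of the $E_j$. The resulting graph $\Gamma$, whose vertices are the spheres and whose edges are the lifted tori, has no multiple edges and no isolated vertices.
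\end{enumerate}

\begin{proposition}\label{prop:chain}
For $m\geq1$ and $2\leq k\leq n$, there is a closed oriented four-manifold $X$ with odd intersection form,
\[
\pi_1(X)=\Z/2m,\qquad (e(X),\sigma(X))=(12n+k,-8n-k),
\]
that contains an admissible union of tori.
\end{proposition}

\begin{proof}
Take $k$ copies $D_1,\ldots,D_k$ of $D$, with Klein bottles $B_i^\pm$ and exceptional spheres $E_i$. The disjoint sets
\[
N_i^\pm=\bigl\{s^2+|y\mp\tfrac12|^2\leq\tfrac1{16}\bigr\}\subset D_i
\]
are neighborhoods of fibers of $B_i^\pm$. For $1\leq i<k$, remove the interiors of $N_i^+$ and $N_{i+1}^-$ and glue their boundaries by $(s,z,y)\mapsto(s,z,\bar y-1)$. These are circle sums along generators, so the result has fundamental group $\Z/2$.

The annuli left from $B_i^+$ and $B_{i+1}^-$ join to form a closed surface $T_i$. It is a circle bundle over a circle whose monodromy is a product of two reflections, so it is a torus. The normal fields $\partial/\partial y_1$ agree under the gluing, so $T_i^2=0$. The tori $T_1,\ldots,T_{k-1}$ are disjoint. The torus $T_i$ meets each of $E_i$ and $E_{i+1}$ once, and it misses the other exceptional spheres. Let $\TT$ be the union of these tori.

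Form circle sums with $n-k$ further copies of $\En$, along generators disjoint from the tori and spheres, and call the result $X_0$. Finally, let $g$ generate $\pi_1(S^1\times S^3)$. Let $X$ be the circle sum of $X_0$, along another such generator, with $S^1\times S^3$, along a loop representing $g^m$. Then $\pi_1(X)=\langle g\mid g^{2m}\rangle$, and $e$ and $\sigma$ are as stated. The form is odd because $E_1^2=-1$.

The punctured sphere $E_1$ kills the meridian of $T_1$ in $\pi_1(X\setminus\TT)$. Inductively, the twice-punctured $E_i$ kills the meridian of $T_i$. Hence $\pi_1(X\setminus\TT)=\pi_1(X)$. Each $T_i$ lies in $X_0$ and contains a generator of $\pi_1(X_0)=\Z/2$, which gives (A1). The cover $\widehat X$ consists of $m$ copies of $X_0$ attached to the $m$-fold cover of $S^1\times S^3$ along generators. This gives (A2). The graph $\Gamma$ is a union of $m$ paths with $k$ vertices each, which gives (A3).
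\end{proof}

We now define the surgery. Let $T$ be a component of an admissible union, and write $\nu T=T\times D^2$ using the pushoff in (A1). Choose a basis $\theta_0,\mu$ of the fundamental group of the pushoff such that
\begin{equation}\label{eq:basis}
\theta_0=1,\qquad \mu^2=1\qquad\text{in }\pi_1(X\setminus\TT).
\end{equation}
Then $\mu$ represents the element of order two in $\pi_1(X)$. Put $\lambda=\partial D^2$. Identify $\nu T$ with $S^1\times C_O$ so that $\mu,\lambda$ are the meridian and longitude of the unknot and the first circle factor represents
\[
\theta=\theta_0\lambda
\]
on the boundary. After inverting $\theta_0$ if necessary, this identification preserves orientation. \emph{Knot surgery on $T$} replaces $S^1\times C_O$ by $S^1\times C_K$, matching $\theta,\mu,\lambda$. For $r\geq1$, let $W_r$ be the result of knot surgery on $r$ parallel copies $T\times\{\mathrm{pt}\}$ of every component of $\TT$, with parallel parametrizations.

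\begin{lemma}\label{lem:group}
There is a degree-one map $W_r\to X$ that induces isomorphisms on fundamental groups and on integral homology.
\end{lemma}

\begin{proof}
There is a degree-one map $C_K\to C_O$ that is the identity on the boundary. It is a homology equivalence and induces the abelianization of $G=\pi_1(C_K)$. These maps and the identity of the complement define $W_r\to X$, which is a homology equivalence by Mayer--Vietoris.

Let $\overline G\subset\pi_1(W_r)$ be the image of one of the copies of $G$. The relations \eqref{eq:basis} hold outside $\nu\TT$, and therefore hold in $W_r$ for each parallel copy. Thus $\mu^2=1$ in $\overline G$, and $\lambda=\theta$ is central in $\overline G$. Surgery on $K$ with one of the coefficients $\pm18$ gives a lens space \cite{FS1}. Hence $\overline G/\langle\lambda\rangle$ is a quotient of the cyclic group $G/\langle\!\langle\mu^{\pm18}\lambda\rangle\!\rangle$. A central extension of a cyclic group is abelian, so $\overline G$ is abelian. The van Kampen presentation of $\pi_1(W_r)$ therefore gives the same group when each copy of $G$ is abelianized. After this change it is the presentation of $\pi_1(X)$.
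\end{proof}

\section{The Real degree and the gluing formula}\label{sec:degree}

In this section an oriented manifold $X$ comes with a double cover $\widetilde X$, possibly trivial, with deck involution $\iota$. Let $\ell$ be the associated local system with fiber $\Z$. Let $\Omega^p_\ell$ denote the imaginary-valued $p$-forms $a$ on $\widetilde X$ with $\iota^*a=-a$, and let $b^p_\ell$ and $b^+_\ell$ be the corresponding Betti numbers. For one step in the proof of Lemma~\ref{lem:knot}, we also allow the cover to be branched along a closed surface. Metrics and sections are always taken upstairs, and the necks below avoid the branch surface.

A \emph{Real structure} $\fs$ is a spin$^c$ structure on $\widetilde X$ together with an antilinear isometric lift $I$ of $\iota$ to the spinors, compatible with Clifford multiplication and satisfying $I^2=1$. Spinors and connections are \emph{Real} if they are $I$-invariant. For an unbranched cover these are the spin$^{c_-}$ structures of \cite[Section~3]{N1}. If they exist, they form a torsor over $H^2(X;\ell)$, and the group of components of the automorphism group of each is $H^1(X;\ell)$. For a trivial cover they are ordinary spin$^c$ structures.

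Suppose that $X$ is closed, four-dimensional, and has $b^1_\ell=0$. Fix an invariant metric and a Real connection $A_0$, and write $A=A_0+a$. The Real monopole map is
\begin{equation}\label{eq:map}
\F(a,\phi)=\bigl(d^*a,\ F_A^+-q(\phi),\ D_A\phi\bigr),
\end{equation}
where $a\in\Omega^1_\ell$ and $\phi$ is a Real positive spinor. We normalize $F_A$ and the quadratic map $q$ so that
\[
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14\scal+F_A^+,\qquad
\langle q(\phi)\phi,\phi\rangle=\tfrac12|\phi|^4.
\]
On each component with trivial cover, we add a variable $\xi\in\R$ and replace $d^*a$ by $d^*a+i\xi\chi$, where $\chi$ is a nonnegative bump function. This removes the constants from the cokernel.

As a map $L^2_3\to L^2_2$, the map $\F$ is the sum of a linear Fredholm operator $\mathcal D$ and a compact map. Its zero set is compact by the usual estimates. If $\mathcal D$ has index zero, define $\deg(X,\fs)$ to be the absolute value of the Leray--Schauder degree of $\F$ on a neighborhood of the zero set. Otherwise put $\deg(X,\fs)=0$. This number is independent of the choices \cite{BF,M}. For connected $X$ with unbranched cover, the index is
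\begin{equation}\label{eq:index}
\tfrac14\bigl(c(\fs)^2-\sigma(X)\bigr)-b^+_\ell,
\end{equation}
where $c(\fs)\in H^2(X;\ell\otimes\R)$ pulls back to $c_1(\fs)$.

The degree is multiplicative under disjoint unions. This includes the case of two nonzero indices with sum zero, because a map of negative index omits values arbitrarily close to zero. If the scalar curvature is positive, $b^+_\ell=0$, and $F_{A_0}=0$, then the origin is the only zero and $\mathcal D$ is invertible, so the degree is one. This applies to $S^4$ with the trivial cover, to $S^4$ with the cover branched along an unknotted sphere, and to $S^1\times S^3$ with its connected double cover.

A \emph{neck} will mean one of the following three-manifolds $Y$, equipped with a Real structure:
\begin{enumerate}
\item[(a)] the round $S^3$, with the trivial cover;
\item[(b)] the product $S^1\times S^2$, with its connected double cover;
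\item[(c)] a flat product $T^3$, with the connected double cover of one circle factor.
\end{enumerate}
In each case $b^1_\ell(Y)=b^2_\ell(Y)=0$. In cases (b) and (c) we also have $b^0_\ell(Y)=0$, and $H^1(Y;\ell)=\Z/2$ is generated by the constant automorphism $-1$. Hence every automorphism on $Y$ extends over a manifold bounded by $Y$. A Real structure on a union along $Y$ is therefore determined by its two restrictions.

The next lemma lets us treat the flat neck as though it had positive scalar curvature.

\begin{lemma}\label{lem:positive}
For each neck there is $\kappa>0$ such that every Real connection $A$ and Real spinor $\psi$ on it satisfy
\[
\int_Y\bigl(|\nabla_A\psi|^2+\tfrac14\scal|\psi|^2\bigr)\geq\kappa\int_Y|\psi|^2.
\]
\end{lemma}

\begin{proof}
Only case (c) needs an argument. The cover is a union of parallel circles, of length $2l$ say, on which $\iota$ is translation by $l$. Parallel transport from $p$ to $\iota p$ followed by $I$ is an antilinear isometry $J$ of the spinor space at $p$. It commutes with Clifford multiplication, so it is a unit multiple of the quaternionic structure, and $J^2=-1$. Since $A$ is Real and $I^2=1$, the map $J^2$ is the holonomy around the circle. Thus $\psi$ is antiperiodic in a parallel frame, and we may take $\kappa=(\pi/2l)^2$.
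\end{proof}

On $\R\times Y$, take $A_0$ to be pulled back from $Y$ with $F_{A_0}=0$. Then $\mathcal D=\partial_t+\mathcal A$, where $\mathcal A$ is the direct sum of the twisted odd signature operator and a Dirac operator on $Y$. It is self-adjoint. By Lemma~\ref{lem:positive} and the values of the Betti numbers, its kernel is zero, except that in case (a) the $dt$-component $a_0$ of $a$ may be constant. In that case call $\int_{\{t\}\times Y}a_0$ the \emph{flux}. For compactly supported $u=(a,\phi)$, with zero flux in case (a), it follows that
\begin{equation}\label{eq:cylinder}
\|u\|_{L^2}\leq C\|\mathcal Du\|_{L^2}.
\end{equation}

\begin{proposition}\label{prop:necks}
Let $X_i=U_i\cup_YV_i$, for $i\in\Z/3$, be closed connected four-manifolds with $b^1_\ell=0$, whose Real structures are identified along a common neck $Y$. In case \textup{(a)}, assume that the covers of the $V_i$ are trivial. Put $X_i'=U_i\cup_YV_{i+1}$. Then, for the glued Real structures,
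\[
\prod_i\deg(X_i)=\prod_i\deg(X_i').
\]
\end{proposition}

\begin{proof}
Mayer--Vietoris gives $b^1_\ell=0$ for every $U_i$, $V_i$ and $X_i'$. The cover of $X_i$, or of $X_i'$, is trivial exactly when that of $U_i$ is trivial. We then place the bump function in $U_i$.

Insert cylinders $[-3L,3L]\times Y$ with the $U_i$ on the left, and choose $A_0$ on them as above. Regard a section over the three cylinders as a triple of sections over one cylinder, and put $N_j=\{|t|\leq jL\}$. Constants $C$ below are independent of $L$. Let $\F$ and $\F'$ be the monopole maps of $\bigsqcup X_i$ and $\bigsqcup X_i'$.

Choose a path $[-1,1]\to SO(3)$, constant near its ends, from the identity to the cyclic permutation. Applying its value at $t/L$ to triples gives isomorphisms $\Theta$ from the domain and target of $\F$ to those of $\F'$. We have
\begin{equation}\label{eq:error}
\Theta^{-1}\F'\Theta=\F+\mathcal R,\qquad
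|\mathcal R(u)|\leq C(L^{-1}+|u|)|u|,
\end{equation}
where $\mathcal R(u)$ is a pointwise polynomial in $u$ supported in $N_1$. Its linear part comes from the derivative of the path. In particular, its $\Omega^0_\ell$-component is a matrix depending only on $t$ applied to the triple $a_0$.

Put $\F_\tau=\F+\tau\mathcal R$ for $0\leq\tau\leq1$, and
\[
\|u\|_*=\|u\|_{L^2(N_1)}+\|u\|_{L^\infty(N_1)}.
\]
We claim that there is $\varepsilon>0$ such that, for large $L$, every zero $u$ of $\F_\tau$ with either $\tau=0$ or $\|u\|_*\leq\varepsilon$ satisfies
\begin{equation}\label{eq:claim}
\|u\|_{L^\infty}\leq C,\qquad \|u\|_*\leq C/L.
\end{equation}
The case $\tau=0$ applies to $\F'$ as well, and $\Theta$ preserves $\|\cdot\|_*$. Thus, for large $L$, the open set $\{\|u\|_*<\varepsilon\}$ contains all zeros of $\F_0$ and $\F_1$, and no $\F_\tau$ vanishes on its boundary. The zeros of the homotopy in its closure form a compact set, by elliptic bootstrapping from the $L^\infty$ bound. The proposition then follows from homotopy invariance of the degree.

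To prove the claim, write $\F(u)=\rho=(\rho_0,\rho_1,\rho_2)=-\tau\mathcal R(u)$. For small $\varepsilon$, the $L^2$ and $L^\infty$ norms of $\rho$ are at most one. In case (a), integrating the first equation over $Y$ gives a homogeneous linear ordinary differential equation for the triple of fluxes. Integrating $d^*a=0$ over the $V_i$ shows that this triple vanishes at $t=3L$. Hence all fluxes vanish. Integration over the $U_i$ with trivial cover then gives $\xi=0$.

We first estimate $\phi$. The usual maximum principle applies wherever $\rho$ vanishes identically, and $|\phi|\leq\varepsilon$ on the support of $\rho$. Hence $\|\phi\|_{L^\infty}\leq C$. For a smooth function $0\leq\beta\leq1$, apply the Weitzenb\"ock formula to $\beta\phi$. Since
\[
D_A(\beta\phi)=\beta\rho_2+d\beta\cdot\phi,\qquad
\langle F_A^+\phi,\phi\rangle=\tfrac12|\phi|^4+\langle\rho_1\phi,\phi\rangle\geq-C|\rho_1|^2,
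\]
we obtain
\[
\int\bigl(|\nabla_A(\beta\phi)|^2+\tfrac14\scal|\beta\phi|^2\bigr)
\leq C\bigl(\|\rho\|_{L^2}^2+\|d\beta\cdot\phi\|_{L^2}^2\bigr).
\]
Take $\beta=1$. Lemma~\ref{lem:positive} on the slices of the cylinders, and the $L^\infty$ bound on their complement, give $\|\phi\|_{L^2}\leq C$. Next take $\beta$ supported in $N_3$ and equal to one on $N_2$, with $|d\beta|\leq2/L$. This gives
\begin{equation}\label{eq:phi}
\|\phi\|_{L^2(N_2)}\leq C\bigl(\|\rho\|_{L^2}+L^{-1}\bigr).
\end{equation}

We next estimate $a$. By the equations, $d^*a$ and $d^+a$ are bounded in $L^2$ and in $L^\infty$. For forms with zero flux we have, uniformly in $L$,
\[
\|a\|_{L^2}\leq C\bigl(\|d^*a\|_{L^2}+\|d^+a\|_{L^2}\bigr).
\]
Indeed, otherwise there are forms of unit norm, with $L\to\infty$, for which $d^*a$ and $d^+a$ tend to zero in $L^2$. Then $da$ tends to zero as well, because $\|da\|^2=2\|d^+a\|^2$. By \eqref{eq:cylinder}, their norms outside $\{|t|\leq3L-1\}$ are bounded below. A subsequence therefore converges locally to a nonzero $L^2$ harmonic form on the cylindrical completion of some $U_i$ or $V_i$. Such forms inject into cohomology \cite[Proposition~4.9]{APS}, which contradicts $b^1_\ell=0$. Thus $a$ is bounded in $L^2$. Local elliptic estimates then bound it in $L^\infty$, proving the first part of \eqref{eq:claim}.

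On the cylinders the quadratic terms of \eqref{eq:map} are now bounded by $C|\phi|$, so $|\mathcal Du|\leq|\rho|+C|\phi|$. Apply \eqref{eq:cylinder} to $\beta u$, where $\beta$ is supported in $N_2$, equals one on $N'=\{|t|\leq L+1\}$, and has $|d\beta|\leq2/L$. Using \eqref{eq:phi} and \eqref{eq:error}, we find
\[
\|u\|_{L^2(N')}\leq C\bigl(\|\rho\|_{L^2}+L^{-1}\bigr)
\leq C(L^{-1}+\varepsilon)\|u\|_{L^2(N_1)}+CL^{-1}.
\]
For small $\varepsilon$ and large $L$, the first term on the right can be absorbed. Hence $\|u\|_{L^2(N')}\leq C/L$. Finally, $|\mathcal Du|\leq C|u|$ on $N'$, so local elliptic estimates give $\|u\|_{L^\infty(N_1)}\leq C/L$. This proves \eqref{eq:claim}.
\end{proof}

Apply the proposition to $U\cup_YV$ and two copies of $U'\cup_YV'$. If $\deg(U'\cup_YV')=1$, the result is
\begin{equation}\label{eq:exchange}
\deg(U\cup_YV)=\deg(U\cup_YV')\,\deg(U'\cup_YV).
\end{equation}

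\section{The degrees of the summands}\label{sec:summands}

In this section $X$ and $X'$ are closed connected oriented four-manifolds with connected unbranched double covers and $b^1_\ell=0$.

\begin{lemma}\label{lem:connected}
Let $N$ be a closed simply connected four-manifold. Then $\deg(X\#N,\fs\#\fs_N)$ equals $\deg(X,\fs)$ if $b_2^+(N)=0$ and $c_1(\fs_N)^2=-b_2(N)$. In all other cases it is zero.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:exchange} with $U'=V'=B^4$ shows that the degree is $\deg(X,\fs)\deg(N,\fs_N)$. The second factor is zero unless the index \eqref{eq:index} of $N$ is zero. In that case the ordinary Seiberg--Witten moduli space of $N$ has expected dimension $-1$, so a small generic perturbation of the curvature equation has no irreducible solutions. If $b_2^+(N)>0$, it has no reducible solutions either. If $b_2^+(N)=0$, the index condition is $c_1(\fs_N)^2=-b_2(N)$, and there is exactly one reducible solution. Its Dirac operator has index zero and is invertible for a generic perturbation. Hence the degree is one.
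\end{proof}

We record a construction of Real structures. Suppose that a spin three- or four-manifold has a double cover pulled back from the connected double cover of a circle. There is then a map $h$ from the cover to $S^1$ with $h\circ\iota=-h$. If $j$ is the quaternionic structure on spinors and $\hat\iota$ is the natural lift of $\iota$, then $I=hj\hat\iota$ is a Real structure. This applies to $S^1\times S^2$, $S^1\times B^3$ and $S^1\times S^3$. Each of these has $H^2(\,\cdot\,;\ell)=0$, so its Real structure is unique.

\begin{lemma}\label{lem:circle}
Form a circle sum of $X$ and $X'$ along loops on which the covers are nontrivial. It has $b^1_\ell=0$, its Real structures correspond to pairs $(\fs,\fs')$, and their degrees are $\deg(X,\fs)\deg(X',\fs')$.
\end{lemma}

\begin{proof}
The first assertion follows from Mayer--Vietoris, and the second from the uniqueness just noted. For the third, apply \eqref{eq:exchange} with $U'=V'=S^1\times B^3$.
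\end{proof}

\begin{lemma}\label{lem:enriques}
Exactly one Real structure on $\En$ has nonzero degree, and that degree is two.
\end{lemma}

\begin{proof}
By uniqueness, the Ricci-flat K\"ahler metric in the hyperplane class of $\widetilde\En$ is invariant under conjugation. The canonical spin$^c$ structure has the Real structure $\fs_0$ given by $I\alpha=\overline{\iota^*\alpha}$ on $(0,*)$-forms, and $c(\fs_0)=0$. Since $b^+_\ell=2$, the index for $\fs_0+x$ is $x^2$. At a zero of $\F$, the Weitzenb\"ock formula gives $\phi=0$ and $F_A^+=0$. Thus $x$ is anti-self-dual, and $x^2=0$ forces it to be torsion. The group $H^2(\En;\ell)$ is torsion free, because $H_1(\En;\ell)=H_1(\Z/2;\ell)=0$. Hence only $\fs_0$ can have nonzero degree.

For $\fs_0$, take $A_0$ to be the spin connection. The origin is the only zero. The kernel of $\mathcal D$ is the plane of Real parallel spinors, and its cokernel is the plane of anti-invariant parallel self-dual forms. The map $q$ sends the first plane to the second and vanishes only at zero. The local Kuranishi map is $-q$ plus terms of higher order, so it suffices to find the degree of $q$. Two spinors have the same image under $q$ precisely when they differ by a unit scalar. For nonzero Real spinors, this scalar is $\pm1$. Thus $q$ induces a double covering of circles.
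\end{proof}

We use the following computation of Miyazawa.

\begin{theorem}[Miyazawa \cite{M}]\label{thm:miyazawa}
Let $S\subset S^4$ be the $0$-twist $1$-roll spin of $K=P(-2,3,7)$. The Real structure on the double cover of $S^4$ branched along $S$ has degree three.
\end{theorem}

This is the case $(p,q)=(0,1)$ of his formula for $p$-twist $q$-roll spins with $p+2q\equiv2\pmod4$.

\begin{lemma}\label{lem:knot}
Let $T\subset X$ be a torus with $\nu T=S^1\times C_O$, such that the cover is trivial on $\theta=S^1\times\{\mathrm{pt}\}$ and nontrivial on $\mu$. Let $X_K$ be the result of replacing $\nu T$ by $S^1\times C_K$. Then $b^1_\ell(X_K)=0$. There is an isometry $H^2(X;\ell)\cong H^2(X_K;\ell)$ and an equivariant bijection $\fs\mapsto\fs_K$ of Real structures, with $\fs_K=\fs$ outside $\nu T$, such that
\[
\deg(X_K,\fs_K)=3^{\delta_T(\fs)}\deg(X,\fs).
\]
Here $\delta_T(\fs)\in\{0,1\}$ depends only on the restriction of $\fs$ to $S^1\times C_O$. Moreover, $\delta_T(\fs+x)\neq\delta_T(\fs)$ exactly when the reduction of $x$ modulo two is nonzero on $T$.
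\end{lemma}

\begin{proof}
The group $H_1(C_K;\ell)$ is the cokernel of $t+1$ on the Alexander module, and $H_2(C_K;\ell)$ is its kernel. Both vanish because $\det K=1$. Hence the degree-one map $C_K\to C_O$ is an equivalence for cohomology with coefficients in $\ell$, and so is $X_K\to X$. This gives $b^1_\ell(X_K)=0$ and the isometry.

For $J=O,K$, let $M_J$ be zero surgery on $J$. It has a Real structure by the construction above. Since $H^2(C_J;\ell)=0$, the Real structure on $C_J$ is unique. On the boundary it agrees with the unique Real structure on the surgery solid torus, so its boundary value does not depend on $J$. Let $\ft^+$ and $\ft^-$ be the mapping tori of its automorphisms $+1$ and $-1$. These are the two Real structures on $S^1\times C_J$, because
\[
H^2(S^1\times C_J;\ell)\cong H^1(C_J;\ell)=\Z/2.
\]
This group maps isomorphically to $H^2(\theta\times\mu;\ell)$ and then to $H^2(\theta\times\mu;\Z/2)$. In particular, $\ft^+$ and $\ft^-$ differ on the boundary. Define $\fs_K$ by keeping the sign, and put $\delta_T(\fs)=1$ for $\ft^+$ and $\delta_T(\fs)=0$ for $\ft^-$. Only the degree formula remains to be proved.

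We first show that the structure $\ft^-$ on $S^1\times M_J$ has degree one. Use a product metric, with $A_0$ pulled back from $M_J$ and $F_{A_0}=0$; this is possible because all $b^p_\ell(M_J)$ vanish. Lift a zero of $\F$ to $\R\times M_J$ and put it in temporal gauge. It becomes a gradient trajectory $\gamma$ of the Chern--Simons--Dirac functional \cite[Section~4]{KM}, with $\gamma(1)=(-e^f)\cdot\gamma(0)$ for some $f\in\Omega^0_\ell(M_J)$. The functional is invariant under $-e^f$, so $\gamma$ is constant. Its connection is fixed by $-e^f$, which forces $df=0$ and hence $f=0$. Its spinor is then fixed by $-1$ and must vanish. It follows that the origin is the only zero of $\F$. The form part of $\mathcal D$ is invertible. So is the Dirac part, whose Fourier modes are $(2p+1)\pi i+D_{M_J}$ with $p\in\Z$ and $D_{M_J}$ self-adjoint. The degree is therefore one.

Apply \eqref{eq:exchange} with $U=X\setminus\Int\nu T$, $V=S^1\times C_K$ and $V'=S^1\times C_O$, taking for $U'$ the product of $S^1$ with the surgery solid torus. This proves the formula for $\ft^-$. The same argument applies if the cover of $U$ is branched.

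The roll spin of a knot $J$ is constructed from a deformation supported in a collar of $\partial C_J$, where it is a full twist along $\lambda$ \cite{Lit}. Thus the ambient sphere has a decomposition
\[
S^4=U''\cup(S^1\times C_J),
\]
in which $U''$ contains the two-knot and the pair $(U'',\text{two-knot})$ does not depend on $J$. The loop $\theta$ has linking number zero with the two-knot, and $\mu$ has linking number one. For $J=O$ the two-knot is trivial, and the degree is one. For $J=K$ the degree is three, by Theorem~\ref{thm:miyazawa}. By the case already proved, the Real structure on $S^1\times C_K$ cannot be $\ft^-$, so it is $\ft^+$. Equation~\eqref{eq:exchange} with $U'=U''$ now gives the factor three for $\ft^+$.
\end{proof}

\section{Irreducibility and homeomorphism types}\label{sec:irreducible}

\begin{proposition}\label{prop:irreducible}
Let $\TT\subset X$ be admissible. The manifolds $W_r$, $r\geq1$, are irreducible, and no two of them are diffeomorphic as oriented manifolds.
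\end{proposition}

\begin{proof}
Let $\widehat W_r$ be the connected $m$-fold cover of $W_r$. By Lemma~\ref{lem:group}, it is obtained from $\widehat X$ by knot surgery on $r$ parallel copies of every lifted torus. Both covers have fundamental group $\Z/2$, and we equip them with their universal double covers.

Let $p$ be the number of copies of $\En$ in (A2). The sphere $E_j$ defines a class $f_j\in H^2(\widehat X;\ell)$, up to sign, and $f_i\cdot f_j=-\delta_{ij}$. By Lemmas~\ref{lem:connected}, \ref{lem:circle} and~\ref{lem:enriques}, the Real structures of nonzero degree on $\widehat X$ are indexed by choices of signs $\epsilon=(\epsilon_j)$, with
\[
\deg(\widehat X,\fs_\epsilon)=2^p,\qquad
\fs_\epsilon-\fs_{\epsilon'}=\sum_j\tfrac12(\epsilon_j-\epsilon_j')f_j.
\]

Let $T$ be the lifted torus corresponding to an edge $ij$ of $\Gamma$. By (A3) and Lemma~\ref{lem:knot}, the value $\delta_T(\fs_\epsilon)$ changes when $\epsilon_i$ or $\epsilon_j$ is reversed, and it does not depend on the other signs. Hence there is $\eta_{ij}=\pm1$ such that $\delta_T(\fs_\epsilon)=1$ exactly when $\epsilon_i\epsilon_j=\eta_{ij}$. The parallel copies of $T$ give the same value, since their parametrized neighborhoods are isotopic. Applying Lemma~\ref{lem:knot} to each torus in turn, we obtain
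\begin{equation}\label{eq:degrees}
\deg(\widehat W_r,\fs_\epsilon)=2^p\,3^{\,r\,n(\epsilon)},\qquad
n(\epsilon)=\#\{\text{edges }ij:\epsilon_i\epsilon_j=\eta_{ij}\}.
\end{equation}
All other Real structures on $\widehat W_r$ have degree zero. The largest degree is strictly increasing in $r$. A diffeomorphism between two of the $W_r$ would lift to the covers, so these manifolds are distinct.

Now write $W_r$ as a smooth connected sum. Since $\pi_1(W_r)$ is finite, one summand $N$ is simply connected. Suppose that $N$ is not a homotopy sphere, so that $b_2(N)>0$. The summand lifts, and we may write $\widehat W_r=W'\#N$. Some degree is nonzero, so Lemma~\ref{lem:connected} shows that $N$ is negative definite. Its form is diagonal by Donaldson's theorem \cite{D}. The characteristic vectors of square $-b_2(N)$ are those with all coordinates $\pm1$ in a diagonal basis. Let $f\in H^2(\widehat W_r;\ell)$ be a member of this basis. Reversing the $f$-coordinate and using Lemma~\ref{lem:connected} again, we see that for \emph{every} $\epsilon$, one of the structures $\fs_\epsilon\pm f$ has the same degree as $\fs_\epsilon$.

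This structure must be some $\fs_{\epsilon'}$. Since $f^2=-1$, it follows that $f=\pm f_j$ for a single $j$. Consequently, reversing $\epsilon_j$ never changes the degree \eqref{eq:degrees}. However, $\Gamma$ has no multiple edges, so we can choose the signs at the neighbors of $j$ to make $\epsilon_i\epsilon_j=\eta_{ij}$ on every edge at $j$. There is at least one such edge. Reversing $\epsilon_j$ then strictly decreases $n(\epsilon)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
Apply Proposition~\ref{prop:irreducible} to the manifold of Proposition~\ref{prop:chain}. By Lemma~\ref{lem:group}, each $W_r$ has fundamental group $\Z/2m$, odd intersection form, and the stated characteristic numbers. The signature is nonzero, so any diffeomorphism between two of them would preserve orientation.

We have $b_2^+=2n-1$ and $b_2^-=10n+k-1$, so the form is diagonal. For a finite cyclic fundamental group, an odd form implies that the universal cover is nonspin \cite[Lemma~5.2]{APSY}. Hambleton and Kreck \cite[Theorem~C]{HKr} show that closed oriented four-manifolds with a given finite cyclic fundamental group are classified up to homeomorphism by the intersection form, the $w_2$-type, and the Kirby--Siebenmann invariant. These agree for $W_r$ and the stated connected sum, since both are smooth and have nonspin universal covers.
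\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor:main}}]
Take $n=k=-c$ in Theorem~\ref{thm:main}. An Einstein four-manifold satisfies \eqref{eq:threehalves}, by the Hitchin--Thorpe inequality \cite{H}. A symplectic structure on one of these irreducible manifolds would be minimal. A minimal symplectic four-manifold with finite fundamental group has $c_1^2\geq0$ \cite{T,Liu}.
\end{proof}

\section{A construction with one blowup}\label{sec:smaller}

\begin{theorem}\label{thm:smaller}
For $m\geq3$, the conclusions of Theorem~\ref{thm:main} also hold for $k=1$ and every $n\geq1$. In particular,
\[
L_{2m}\#\CP\#10\CPb
\]
has infinitely many irreducible smooth structures.
\end{theorem}

We use a single copy of $D$ and join its two Klein bottles through the summand $S^1\times S^3$. In the $m$-fold cover, the resulting tori connect different lifts of the same exceptional sphere.

\begin{proof}
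Let $Z=S^1\times S^3$, with $\pi_1(Z)=\langle g\rangle$, and let $R=S^1\times O\subset Z$. The $(m,1)$-curve $v\subset R$ represents $g^m$. Choose coordinates
\[
\nu R=\bigl([-1,1]\times S^1\times D^2\bigr)\big/\,(1,z,y)\sim(-1,z,y)
\]
in which $v=\{s=0,\ y=0\}$. Let $R^\pm$ be the tori $y=\pm\frac12$. We take these coordinates and those in \eqref{eq:nuB} to be positively oriented. Remove the set $\{s^2+|y|^2<\frac12\}$ from both $D$ and $Z$, and glue the boundaries by
\[
(s,z,y_1,y_2)\longmapsto(y_1,z,s,y_2).
\]
This is a circle sum with fundamental group $\langle g\mid g^{2m}\rangle$.

Each of $B^+,B^-,R^+,R^-$ leaves an annulus whose boundary circles lie at $s=\pm\frac12$. The gluing attaches the two ends of the $B^+$-annulus to the ends $s=\frac12$ of the two $R^\pm$-annuli. It attaches the two ends of the $B^-$-annulus to their ends $s=-\frac12$. The union $T$ is a circle bundle over a circle whose monodromy is a product of two reflections, so it is a torus. Form circle sums with $n-1$ further copies of $\En$, along loops representing $g^m$ that avoid $\nu B$, $\nu R$ and the exceptional sphere. The resulting manifold $X$ has odd form, group $\Z/2m$, and $(e,\sigma)=(12n+1,-8n-1)$. We show that $T$ is admissible.

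Consider the remaining parts of the hypersurfaces
\[
\{y_2=0,\ |y_1|\geq\tfrac12\}\subset\nu B,\qquad
\{y_2=0,\ |y_1|\leq\tfrac12\}\subset\nu R.
\]
They match under the gluing. The first is a circle bundle over two annuli, and the second is a circle bundle over a band joining these annuli. Their union $\Pi$ is therefore a circle bundle over a pair of pants. Its boundary consists of $T$ and the two Klein bottles $y=\pm1$ in $\partial\nu B$. The inward normal of $\Pi$ shows that $T^2=0$ and defines a pushoff of $T$.

The group $\pi_1(\Pi)$ is generated by the fiber and by one cross-section of each of these two Klein bottles, joined to the basepoint. By Lemma~\ref{lem:klein}, the fiber generates $\pi_1(D\setminus\Int\nu B)=\Z/2$. After multiplying the cross-sections by the fiber if necessary, both are nullhomotopic in $D\setminus\Int\nu B$. Thus the image of $\pi_1(\Pi\setminus T)$ in $\pi_1(X\setminus T)$ is generated by the fiber, whose square is trivial. The fiber represents $g^m\neq1$ in $\pi_1(X)$. This proves (A1).

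In the $m$-fold cover of $Z$, the curve $v$ lifts to generators $v_i$, $i\in\Z/m$, and a copy $D_i$ of $D$ is attached along each. The further copies of $\En$ lift in the same way, which proves (A2). The curves $v_i$ divide the inverse image of $R$ into $m$ annuli. Number them cyclically. A lift of $T$ then consists of the $B^+$-annulus in $D_i$, the $B^-$-annulus in $D_{i+1}$, and two annuli joining them. It meets the exceptional spheres of $D_i$ and $D_{i+1}$ once each and misses the others. Hence $\Gamma$ is a cycle of length $m$, which has no multiple edges because $m\geq3$. This proves (A3).

Proposition~\ref{prop:irreducible} now gives the infinite irreducible family. Its homeomorphism type is identified exactly as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
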